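\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{chunk}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\hh}{\operatorname{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\lotimes}{\otimes^{\mathsf{L}}}
\newcommand{\V}{\operatorname{V}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\rgam}{\mathsf{R}\Gamma}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\grade}{\operatorname{grade}}
\newcommand{\rank}{\operatorname{rank}}
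\newcommand{\pdim}{\operatorname{proj.dim}}
\newcommand{\height}{\operatorname{ht}}
\newcommand{\lra}{\longrightarrow}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{theorem}

\title[A New Intersection Theorem for Betti numbers]{A New
  Intersection Theorem\\ for jumps in Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
  We extend the Improved New Intersection Theorem to complexes whose
  homology need not be torsion: Let $I$ be an ideal in a local ring
  $R$. If the total Betti number of a finite free $R$-complex of
  length $n$ is at most $\rho$ outside $\V(I)$ and larger than $\rho$
  at the maximal ideal, then $\dim R-\dim R/I$ is at most
  $2n(\rho+1)^2$. The ranks of the free modules and the characteristic
  of $R$ do not enter the bound, and a refined version recovers the
  Eagon--Northcott bound for determinantal ideals in characteristic
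  zero. One consequence is that, in any noetherian ring, the
  non-complete intersection locus of a perfect ideal has codimension
  bounded in terms of the grade alone.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Let $(R,\m,k)$ be a local ring and consider a complex of finitely
generated free modules,
\begin{equation*}
  F \colon 0 \lra F_n \lra \cdots \lra F_1 \lra F_0 \lra 0 \:.
\end{equation*}
Its total Betti number at a prime ideal $\q$ is the rank $\beta(F,\q)$
of the vector space $\hh(F\otimes_Rk(\q))$. This number can only go up
under specialization, and the question we address is how small the
locus where it goes up can be.

Two classical theorems answer the question in extreme cases. The first
is the New Intersection Theorem of Peskine and Szpiro \cite{PS} and
Roberts \cite{Rob}:
\begin{enumerate}
\item If $\beta(F,\q)=0$ holds for all $\q\ne\m$ and $\beta(F,\m)$ is
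  nonzero, then one has $\dim R\leq n$.
\end{enumerate}
The second is Eagon and Northcott's \cite{EN} bound on the height of
an ideal of minors, which extends the theorems of Krull and Macaulay.
It can be phrased like this:
\begin{enumerate}\setcounter{enumi}{1}
\item Assume that $n$ is $1$. If $\hh_0(F\otimes_Rk(\q))$ and
  $\hh_1(F\otimes_Rk(\q))$ have ranks at most $a$ and $b$ for all
  $\q\ne\m$, and $\beta(F,\m)$ exceeds $a+b$, then one has
  $\dim R\leq (a+1)(b+1)$.
\end{enumerate}
Thus, (1) allows any length but no homology on the punctured spectrum,
while (2) allows homology but only a single matrix. Neither bound
involves the ranks of the modules $F_i$. That feature is lost if one
treats a longer complex by applying (2) to each differential, and the
sharper estimates for ideals of minors obtained by Eisenbud, Huneke,
and Ulrich \cite{EHU} likewise involve the size of the matrix or an
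analytic spread.

The Improved New Intersection Theorem, which goes back to Evans and
Griffith \cite{EG}, strengthens (1) in a different way. Building on
work of Avramov, Iyengar, and Neeman \cite{AIN}, Christensen and
Ferraro \cite[Theorem 2.2]{CF} proved it in this form:
\begin{enumerate}\setcounter{enumi}{2}
\item If the modules $\hh_i(F)$ for $i>0$ and a minimal generator of
  $\hh_0(F)$ are $I$-torsion, then one has $\dim R-\dim R/I\leq n$.
\end{enumerate}
The generator defines a morphism $R\to F$ that is zero on the open set
$U=\Spec R\setminus\V(I)$ and nonzero at $\m$. Our main result,
Theorem \ref{thm:main}, replaces ``zero'' by ``of small rank'':
\begin{enumerate}\setcounter{enumi}{3}
\item Let $\varphi\colon G\to F$ be a morphism of finite free
  complexes concentrated in degrees $0,\ldots,n$. Assume that on $U$
  it factors through a complex of vector bundles whose fibers have
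  even homology of rank at most $a$ and odd homology of rank at most
  $b$. If the rank of $\hh(\varphi\otimes_Rk)$ exceeds $a+b$, then one
  has
  \begin{equation*}
    \dim R-\dim R/I\leq
    \begin{cases}
      n(a+1)(b+1) & \text{if $(a+b+1)!$ is a unit in $R$,}\\
      2n(a+b+1)^2 & \text{in general.}
    \end{cases}
  \end{equation*}
\end{enumerate}
The case $a=0=b$ yields (1) and (3). For $n=1$ and $\varphi$ the
identity, the first bound is the one in (2). It is, therefore, sharp
in both of these cases.

Applied to identity morphisms, (4) is a principal ideal theorem for
complexes: Over any noetherian ring, each component of the locus
$\beta(F,-)>\rho$ has codimension at most $2n(\rho+1)^2$. The same
bound then holds for the cohomology jump loci of a proper flat family
of relative dimension $n$; see Corollaries \ref{cor:height} and
\ref{cor:families}.

The theorem also bears on Hartshorne's conjecture \cite{Har} that
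smooth varieties of small codimension are complete intersections. In
its local form, the problem is to bound the codimension of the
non-complete intersection locus of an ideal in terms of its height.
For perfect ideals of grade $2$ and Gorenstein ideals of grade $3$
such bounds come from the structure theorems of Hilbert--Burch and
Buchsbaum--Eisenbud \cite{BE}. The general criteria of Faltings
\cite{Fal}, Huneke \cite{Hun}, and Erman, Sam, and Snowden \cite{ESS}
depend on further data, such as the number of equations, the analytic
spread, or the degree. We obtain the bound $2c(2^c+1)^2$ for perfect
ideals of any grade $c$ in any noetherian ring, singular rings and
rings of positive or mixed characteristic included. This falls short
of the conjecture, which predicts a linear bound and does not assume
perfection.

The idea behind (4) is to apply to $\varphi$ a Schur functor that
vanishes on $U$ but not at $\m$. The vanishing of Schur functors on
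graded vector spaces in characteristic zero was determined by Berele
and Regev \cite{BR}, and Deligne \cite{Del} made it a finiteness
condition in tensor categories. Tensor powers of morphisms are the
main tool in \cite{AIN}, and exterior powers of monads are used by
Kumar, Peterson, and Rao \cite{KPR}. To handle residue characteristic
$p$ we construct partitions of quadratic size whose idempotents are
$p$-integral and still detect the jump; idempotents of symmetric
groups play a similar role in J.~H.~Smith's construction of finite
spectra, see \cite[Appendix C]{Rav}. The deep input is Andr\'e's
theorem \cite{And} that big Cohen--Macaulay modules exist, which we
use through the depth inequality in \cite{CF}.

\section{Schur functors of complexes}
\noindent
All rings that serve as base rings are commutative and noetherian. In
this section $p$ is a prime or zero, and $\ZZ_{(p)}$ is the
localization of $\ZZ$ at $(p)$, so $\ZZ_{(0)}$ is $\QQ$. A local ring
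with residue characteristic $p$ is a $\ZZ_{(p)}$-algebra. The goal of
the section is Theorem \ref{thm:separate}, which provides a direct
summand of a tensor power that tells a graded vector space from all
those of a given smaller size.

\begin{chunk}
  Complexes are indexed homologically. A graded vector space has
  \emph{size} $(a\,|\,b)$ if its components of even degree have total
  rank $a$ and those of odd degree have total rank $b$. It has size
  \emph{at most} $(a\,|\,b)$ if these ranks are at most $a$ and at
  most $b$, respectively. For integers $a,b\geq 0$ set
  \begin{equation}\label{eq:N}
    N_p(a,b)=
    \begin{cases}
      (a+1)(b+1) & \text{if $p=0$ or $p>a+b+1$,}\\
      2(a+b+1)^2 & \text{otherwise.}
    \end{cases}
  \end{equation}
  This number is symmetric in $a$ and $b$, it never exceeds
  $2(a+b+1)^2$, and one has $N_p(0,0)=1$ for every $p$.
\end{chunk}

\begin{chunk}\label{chk:action}
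  Let $X$ be a bounded complex of vector bundles on a scheme over
  $\ZZ_{(p)}$; a finite free complex over a $\ZZ_{(p)}$-algebra is an
  example. The symmetric group $\Sym_N$ acts on $X^{\otimes N}$ by
  morphisms of complexes, permuting the factors with the Koszul sign
  rule. For an idempotent $e$ in the group algebra
  $\ZZ_{(p)}[\Sym_N]$, the image $eX^{\otimes N}$ is a direct summand
  of $X^{\otimes N}$. It is, therefore, a bounded complex of vector
  bundles, and its formation commutes with base change. Over a field,
  the K\"unneth isomorphism is $\Sym_N$-equivariant and yields a
  natural isomorphism
  \begin{equation}\label{eq:kunneth}
    \hh(eX^{\otimes N})\cong e\hh(X)^{\otimes N} \:.
  \end{equation}
  Tensor powers of bounded complexes of vector bundles compute derived
  tensor powers, and the derived category is symmetric monoidal. The
  action of $e$ is thus natural with respect to morphisms in the
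  derived category.
\end{chunk}

\begin{chunk}\label{chk:hook}
  We identify a partition $\lambda$ of $N=|\lambda|$ with its Young
  diagram, that is, the set of pairs $(i,j)$ of positive integers with
  $j\leq\lambda_i$. The hook length of a box $(i,j)$ in $\lambda$ is
  $1$ plus the number of boxes after it in row $i$ plus the number of
  boxes after it in column $j$. Write $h_\lambda$ for the product of
  all hook lengths and $\chi_\lambda$ for the irreducible character of
  $\Sym_N$ attached to $\lambda$. The character is integer valued, and
  the hook length formula reads $\chi_\lambda(1)=N!/h_\lambda$; see
  James and Kerber \cite[Chapter 2]{JK}. The corresponding central
  idempotent in $\QQ[\Sym_N]$ is, therefore,
  \begin{equation*}
    e_\lambda=\frac{1}{h_\lambda}
    \sum_{\sigma\in\Sym_N}\chi_\lambda(\sigma)\,\sigma \:.
  \end{equation*}
  One calls $\lambda$ a \emph{$p$-core} if no hook length is a
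  multiple of $p$; for $p=0$ this is no restriction. If $\lambda$ is a
  $p$-core, then $e_\lambda$ belongs to $\ZZ_{(p)}[\Sym_N]$.

  For a graded $\QQ$-vector space $W$ of size $(a\,|\,b)$, the Hook
  Theorem of Berele and Regev \cite{BR}, see also \cite[Corollaire
  1.9]{Del}, says:
  \begin{equation}\label{eq:hook}
    e_\lambda W^{\otimes N}=0 \quad\text{if and only if}\quad
    (a+1,b+1)\in\lambda \:.
  \end{equation}
\end{chunk}

For $p$-cores the Hook Theorem does not depend on the field.

\begin{lemma}\label{lem:hook}
  Let $\lambda$ be a $p$-core with $N$ boxes and $K$ a field that is a
  $\ZZ_{(p)}$-algebra. The equivalence \eqref{eq:hook} holds for every
  graded $K$-vector space $W$ of size $(a\,|\,b)$.
\end{lemma}

\begin{proof}
  A choice of homogeneous basis gives $W\cong K\otimes_{\ZZ_{(p)}}L$
  for a graded free $\ZZ_{(p)}$-module $L$. The module
  $e_\lambda L^{\otimes N}$ is a direct summand of a finitely
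  generated free module over a local ring, so it is free. Its base
  changes to $K$ and to $\QQ$ are $e_\lambda W^{\otimes N}$ and
  $e_\lambda(\QQ\otimes L)^{\otimes N}$. These two vector spaces thus
  have the same rank, and \eqref{eq:hook} applies to the second one.
\end{proof}

Next we show that there are enough small $p$-cores.

\begin{lemma}\label{lem:core}
  Let $a,b,a',b'$ be nonnegative integers with $a'+b'>a+b$. There
  exists a $p$-core $\lambda$ with
  \begin{equation*}
    (a+1,b+1)\in\lambda\:,\quad (a'+1,b'+1)\notin\lambda\:,
    \quad\text{and}\quad |\lambda|\leq N_p(a,b) \:.
  \end{equation*}
\end{lemma}

\begin{proof}
  At least one of the inequalities $a'>a$ and $b'>b$ holds.
  Transposition of diagrams preserves hook lengths and $N_p$ is
  symmetric, so we may assume that $a'>a$ holds.

  If $p=0$ or $p>a+b+1$, then take the rectangle with $a+1$ rows and
  $b+1$ columns. Its hook lengths are at most $a+b+1$, so it has all
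  the required properties.

  In the remaining case set $s=\lfloor p/2\rfloor$ and
  $t=\lceil p/2\rceil$. One has $s+t=p$ and $1\leq s\leq t\leq 2s$.
  Consider the set
  \begin{equation*}
    \lambda=\Bigl\{(i,j)\ \Big|\ i,j\geq 1 \ \text{ and }\
    \Bigl\lceil\frac{i-a-1}{s}\Bigr\rceil+
    \Bigl\lceil\frac{j-b-1}{t}\Bigr\rceil\leq 0\Bigr\} \:.
  \end{equation*}
  It is finite and closed under decreasing either coordinate, so it is
  a Young diagram: a staircase with steps of height $s$ and width $t$.
  It contains $(a+1,b+1)$. It does not contain $(a'+1,b'+1)$, as one
  has
  \begin{equation*}
    \Bigl\lceil\frac{a'-a}{s}\Bigr\rceil+
    \Bigl\lceil\frac{b'-b}{t}\Bigr\rceil
    \geq\frac{a'-a}{s}+\frac{b'-b}{t}
    \geq\frac{(a'+b')-(a+b)}{t}>0 \:;
  \end{equation*}
  here the second inequality uses $a'>a$ and $s\leq t$.

  To see that $\lambda$ is a $p$-core, take a box $(i,j)$ in $\lambda$
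  and write
  \begin{equation*}
    i=a+1+us-x \quad\text{and}\quad j=b+1+vt-y
  \end{equation*}
  with integers $u$, $v$, $x$, $y$ subject to $0\leq x<s$ and
  $0\leq y<t$. The two ceilings in the definition of $\lambda$ are
  then $u$ and $v$. Consequently, row $i$ ends in column $b+1-ut$,
  column $j$ ends in row $a+1-vs$, and the hook length of $(i,j)$ is
  \begin{equation*}
    1+(b+1-ut-j)+(a+1-vs-i)=-(u+v)p+(x+y+1) \:.
  \end{equation*}
  It is not a multiple of $p$, since one has $1\leq x+y+1\leq p-1$.

  Finally, the same formulas with $j=1$ and with $i=1$ show that the
  numbers of rows and columns in $\lambda$ are
  \begin{equation*}
    a+1+s\lfloor b/t\rfloor\leq a+b+1 \quad\text{and}\quad
    b+1+t\lfloor a/s\rfloor\leq 2a+b+1 \:.
  \end{equation*}
  Thus $|\lambda|$ is at most $2(a+b+1)^2$.
\end{proof}

\begin{theorem}\label{thm:separate}
  Let $a,b,a',b'$ be nonnegative integers with $a'+b'>a+b$. There
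  exist a positive integer $N\leq N_p(a,b)$ and an idempotent $e$ in
  $\ZZ_{(p)}[\Sym_N]$ such that the following hold for every field $K$
  that is a $\ZZ_{(p)}$-algebra and every graded $K$-vector space $W$.
  \begin{enumerate}
  \item[(a)] If $W$ has size at most $(a\,|\,b)$, then one has
    $eW^{\otimes N}=0$.
  \item[(b)] If $W$ has size $(a'\,|\,b')$, then one has
    $eW^{\otimes N}\ne0$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Take $\lambda$ from Lemma \ref{lem:core} and set $N=|\lambda|$ and
  $e=e_\lambda$. A Young diagram that contains $(a+1,b+1)$ contains
  every box $(i,j)$ with $i\leq a+1$ and $j\leq b+1$, so both claims
  follow from Lemma \ref{lem:hook}.
\end{proof}

\section{A New Intersection Theorem for Betti numbers}
\noindent
Unless otherwise stated, $(R,\m,k)$ is from now on a local ring and
$p$ is the characteristic of $k$.

\begin{chunk}\label{chk:U}
  Let $I$ be a proper ideal in $R$ and set $U=\Spec R\setminus\V(I)$.
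  We write $\D(R)$ and $\D(U)$ for the derived categories of
  $R$-modules and of quasi-coherent sheaves on $U$. The restriction
  functor $X\mapsto X|_U$ is left adjoint to $\rgam(U,-)$, and the
  unit of this adjunction is the second morphism in an exact triangle
  \begin{equation}\label{eq:triangle}
    \rgam_IX\lra X\lra\rgam(U,X|_U)\lra \:.
  \end{equation}
  We say that a bounded complex $\cE$ of vector bundles on $U$ has
  \emph{size at most $(a\,|\,b)$} if the graded vector space
  $\hh(\cE\otimes k(\q))$ has size at most $(a\,|\,b)$ for every $\q$
  in $U$. This puts no bound on the ranks of the bundles $\cE_i$.
\end{chunk}

\begin{chunk}\label{chk:M}
  By Andr\'e \cite{And}, the ring $R$ has a big Cohen--Macaulay
  module; let $M$ be its $\m$-adic completion. One has $M/\m M\ne0$,
  and $M$ is derived $\m$-complete of depth $\dim R$; see \cite[Remark
  2.6]{CF}. For derived $\m$-complete complexes, Christensen and
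  Ferraro \cite[Corollary 1.5]{CF} prove the inequality
  $\depth_RM\leq\depth_R(I,M)+\dim R/I$. In terms of local cohomology,
  it says:
  \begin{equation}\label{eq:depth}
    \hh^i_I(M)=0 \quad\text{for}\quad i<\dim R-\dim R/I \:.
  \end{equation}
\end{chunk}

The next lemma is the case $a=0=b$ of the main theorem. It is a
reformulation of the Improved New Intersection Theorem for morphisms,
in the spirit of \cite{AIN}.

\begin{lemma}\label{lem:zero}
  Let $I$ be a proper ideal in $R$ and $\psi\colon G\to F$ a morphism
  of finite free $R$-complexes with $G_i=0$ for $i<0$ and $F_i=0$ for
  $i>n$. If $\psi|_U$ is zero in $\D(U)$ and $\hh(\psi\otimes_Rk)$ is
  nonzero, then $n\geq\dim R-\dim R/I$ holds.
\end{lemma}

\begin{proof}
  Set $c=\dim R-\dim R/I$ and suppose that $n<c$ holds. By adjunction,
  the composite $G\to F\to\rgam(U,F|_U)$ is zero, so by
  \eqref{eq:triangle} the morphism $\psi$ factors in $\D(R)$ through
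  $\rgam_IF$. With $M$ as in \ref{chk:M}, it follows that
  $\psi\otimes_RM$ factors as
  \begin{equation*}
    G\otimes_RM\lra(\rgam_IF)\lotimes_RM\simeq F\otimes_R\rgam_IM
    \lra F\otimes_RM \:.
  \end{equation*}
  By \eqref{eq:depth} the homology of $\rgam_IM$ lies in degrees at
  most $-c$, so the homology of $F\otimes_R\rgam_IM$ lies in degrees
  at most $n-c<0$. As $G\otimes_RM$ is concentrated in nonnegative
  degrees, the first morphism in the display is zero in $\D(R)$, and
  hence so is $\psi\otimes_RM$.

  Now apply $-\lotimes_Rk$ and pass to homology. By the K\"unneth
  formula, the map
  \begin{equation*}
    \hh(\psi\otimes_Rk)\otimes_k\hh(M\lotimes_Rk)
  \end{equation*}
  is zero. That is impossible, as the map $\hh(\psi\otimes_Rk)$ and
  the vector space $\hh_0(M\lotimes_Rk)=M/\m M$ are both nonzero.
\end{proof}

\begin{theorem}\label{thm:main}
  Let $I$ be a proper ideal in $R$ and $\varphi\colon G\to F$ a
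  morphism of finite free $R$-complexes with $G_i=0$ for $i<0$ and
  $F_i=0$ for $i>n$. Set $U=\Spec R\setminus\V(I)$, and assume that
  $\varphi|_U$ factors in $\D(U)$ through a bounded complex of vector
  bundles of size at most $(a\,|\,b)$. If the linear map
  $\hh(\varphi\otimes_Rk)$ has rank larger than $a+b$, then one has
  \begin{equation*}
    \dim R-\dim R/I\leq n\,N_p(a,b) \:.
  \end{equation*}
\end{theorem}

\begin{proof}
  Let $W$ be the image of $\hh(\varphi\otimes_Rk)$ and $(a'\,|\,b')$
  its size. By hypothesis one has $a'+b'>a+b$; in particular, $W$ is
  nonzero and $n$ is nonnegative. Choose $N\leq N_p(a,b)$ and $e$ as
  in Theorem \ref{thm:separate}, and consider the morphism
  \begin{equation*}
    \psi=e\circ\varphi^{\otimes N}\colon
    G^{\otimes N}\lra F^{\otimes N} \:.
  \end{equation*}
  Its source is concentrated in nonnegative degrees and its target in
  degrees at most $nN$. The asserted inequality thus follows from
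  Lemma \ref{lem:zero} once we show that $\hh(\psi\otimes_Rk)$ is
  nonzero and $\psi|_U$ is zero.

  The K\"unneth isomorphism identifies $\hh(\psi\otimes_Rk)$ with
  $e\circ\hh(\varphi\otimes_Rk)^{\otimes N}$. The image of this map is
  $eW^{\otimes N}$, which is nonzero by Theorem
  \ref{thm:separate}(b).

  Next, write $\varphi|_U=\delta\circ\gamma$ with morphisms
  $\gamma\colon G|_U\to\cE$ and $\delta\colon\cE\to F|_U$ in $\D(U)$,
  where $\cE$ is a bounded complex of vector bundles of size at most
  $(a\,|\,b)$. For every $\q$ in $U$ the field $k(\q)$ is a
  $\ZZ_{(p)}$-algebra, and one has
  \begin{equation*}
    \hh\bigl((e\cE^{\otimes N})\otimes k(\q)\bigr)
    \cong e\hh(\cE\otimes k(\q))^{\otimes N}=0 \:,
  \end{equation*}
  where the isomorphism comes from \ref{chk:action} and the vanishing
  from Theorem \ref{thm:separate}(a). A bounded complex of vector
  bundles with exact fibers is exact by Nakayama's Lemma, so
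  $e\cE^{\otimes N}$ is zero in $\D(U)$. The endomorphism $e$ of
  $\cE^{\otimes N}$ factors through this complex and is, therefore,
  zero in $\D(U)$. Naturality of the action of $e$ now yields
  \begin{equation*}
    \psi|_U=e\circ\delta^{\otimes N}\circ\gamma^{\otimes N}
    =\delta^{\otimes N}\circ e\circ\gamma^{\otimes N}=0 \:.\qedhere
  \end{equation*}
\end{proof}

\begin{remark}\label{rmk:special}
  In the setting of statement (3) in the introduction, let
  $\varphi\colon R\to F$ send $1$ to a representative of the
  $I$-torsion minimal generator. The map $\hh(\varphi\otimes_Rk)$ has
  rank $1$. On $U$ the augmentation $F\to\hh_0(F)$ is a
  quasi-isomorphism and its composite with $\varphi$ vanishes, so
  $\varphi|_U$ factors through the zero complex. As $N_p(0,0)$ is $1$,
  Theorem \ref{thm:main} gives (3).

  Let $F$ instead be the complex $R^v\to R^u$ defined by a matrix, and
  assume that the ideal $I$ of $t\times t$ minors is proper, where
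  $1\leq t\leq\min\{u,v\}$. The complex $F|_U$ has size at most
  $(u-t\,|\,v-t)$, and $\hh(F\otimes_Rk)$ has rank larger than
  $u+v-2t$. For $p=0$ or $p>u+v-2t+1$, the theorem applied to the
  identity on $F$ yields $\dim R-\dim R/I\leq(u-t+1)(v-t+1)$. Equality
  holds for generic matrices.
\end{remark}

\begin{chunk}\label{chk:betti}
  For a finite free complex $F$ over a ring $R$ and a prime ideal $\q$
  set
  \begin{equation*}
    \beta_i(F,\q)=\rank_{k(\q)}\hh_i(F\otimes_Rk(\q))
    \quad\text{and}\quad
    \beta(F,\q)=\sum_i\beta_i(F,\q) \:.
  \end{equation*}
  These functions of $\q$ are upper semicontinuous, since the rank of
  a matrix is lower semicontinuous. The alternating sum
  $\sum_i(-1)^i\beta_i(F,\q)$ equals $\sum_i(-1)^i\rank_RF_i$, so it
  is independent of $\q$.
\end{chunk}

\begin{corollary}\label{cor:jump}
  Let $I$ be a proper ideal in $R$, let $F$ be a finite free
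  $R$-complex concentrated in degrees $0,\ldots,n$, and let $\rho$ be
  a nonnegative integer. If $\beta(F,\q)\leq\rho<\beta(F,\m)$ holds
  for every prime ideal $\q$ not in $\V(I)$, then one has
  \begin{equation*}
    \dim R-\dim R/I\leq 2n(\rho+1)^2 \:.
  \end{equation*}
  If $(\rho+1)!$ is a unit in $R$, then the bound can be replaced by
  $n(\rho+2)^2/4$.
\end{corollary}

\begin{proof}
  If $U$ is empty, then the left-hand side is zero. Otherwise, choose
  $\q$ in $U$ with $\beta(F,\q)$ as large as possible, and let
  $(a\,|\,b)$ be the size of $\hh(F\otimes_Rk(\q))$. The size
  $(a''\,|\,b'')$ at any other point of $U$ satisfies
  $a''+b''\leq a+b$ and, by \ref{chk:betti}, also $a''-b''=a-b$. Thus
  $F|_U$ has size at most $(a\,|\,b)$. As $a+b\leq\rho<\beta(F,\m)$
  holds, Theorem \ref{thm:main} applies to the identity on $F$. Both
  bounds follow from \eqref{eq:N}; for the second one, notice that $p$
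  is zero or larger than $\rho+1$ and that
  $(a+1)(b+1)\leq(a+b+2)^2/4$ holds.
\end{proof}

\begin{corollary}\label{cor:height}
  Let $R$ be a ring, not necessarily local, $F$ a finite free
  $R$-complex concentrated in degrees $0,\ldots,n$, and $\rho$ a
  nonnegative integer. Every prime ideal $\p$ that is minimal with the
  property $\beta(F,\p)>\rho$ satisfies
  \begin{equation*}
    \height\p\leq 2n(\rho+1)^2 \:.
  \end{equation*}
\end{corollary}

\begin{proof}
  Apply Corollary \ref{cor:jump} to the $R_\p$-complex $F_\p$ and the
  ideal $\p R_\p$.
\end{proof}

For families of curves, statement (2) in the introduction gives the
classical estimate on the codimension of Brill--Noether loci. Here is
a counterpart in any dimension.

\begin{corollary}\label{cor:families}
  Let $X\to S$ be a proper morphism of noetherian schemes with fibers
  of dimension at most $n$, and let $\cF$ be a coherent sheaf on $X$
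  that is flat over $S$. For every integer $\rho\geq0$, each
  irreducible component of the closed set
  \begin{equation*}
    \Bigl\{s\in S\ \Big|\
    \sum_i\rank_{k(s)}\hh^i(X_s,\cF_s)>\rho\Bigr\}
  \end{equation*}
  has codimension at most $2n(\rho+1)^2$ in $S$.
\end{corollary}

\begin{proof}
  Let $R$ be the local ring of $S$ at the generic point of a
  component. There is a finite free $R$-complex $F$ with
  $\hh_{n-i}(F\otimes_Rk(\q))\cong\hh^i(X_\q,\cF_\q)$ for all $i$ and
  all $\q$ in $\Spec R$; see Mumford \cite[\S5]{Mum}. After removal of
  contractible summands, the differential of $F\otimes_Rk$ is zero.
  The closed fiber has cohomology only in degrees $0,\ldots,n$, so $F$
  is then concentrated in those degrees, and Corollary
  \ref{cor:height} applies.
\end{proof}

\section{Complete intersections and vector bundles}
\noindent
The results above apply whenever the Betti numbers of a short complex
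are known on the punctured spectrum. We treat the cases where the
complex is locally a Koszul complex or locally a free module.

\begin{theorem}\label{thm:ci}
  Let $J$ be a proper ideal in $R$ with $\pdim_RR/J=n$ finite, and let
  $c$ be a positive integer. Assume that for every $\q\ne\m$ in
  $\V(J)$ the ideal $J_\q$ is generated by an $R_\q$-regular sequence
  of length $c$. If one has
  \begin{equation*}
    \dim R>2n(2^c+1)^2 \:,
  \end{equation*}
  then $J$ is generated by an $R$-regular sequence of length $c$.
\end{theorem}

\begin{proof}
  Let $F$ be the minimal free resolution of $R/J$ and $\q\ne\m$ a
  prime ideal. If $\q$ does not contain $J$, then $\beta(F,\q)$ is
  zero. If it does, then $(R/J)_\q$ is minimally resolved by a Koszul
  complex, so one has $\beta_i(F,\q)=\binom{c}{i}$ and
  $\beta(F,\q)=2^c$.

  We apply Corollary \ref{cor:jump} twice, with $I=\m$. As
  $\beta(F,\m)$ is positive and $\dim R$ exceeds $2n$, the case
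  $\rho=0$ shows that some prime ideal $\q\ne\m$ contains $J$. The
  case $\rho=2^c$ shows that $\beta(F,\m)$ is at most $2^c$. By
  minimality of $F$ one now has
  \begin{equation*}
    2^c\geq\sum_i\rank_RF_i\geq\sum_i\beta_i(F,\q)
    =\sum_i\binom{c}{i}=2^c \:,
  \end{equation*}
  where the second inequality holds term by term. It follows that
  $F_i$ has rank $\binom{c}{i}$ for every $i$. In particular, $J$ is
  generated by $c$ elements and $\pdim_RR/J$ is $c$.

  The Auslander--Buchsbaum Formula yields $\depth R\geq c$, and by
  hypothesis $\depth R_\q\geq c$ holds for the other prime ideals $\q$
  in $\V(J)$. The grade of $J$ is the least of these depths, so it is
  at least $c$. Thus the $c$ generators of $J$ form a regular
  sequence; see \cite[Proposition 1.2.10 and Corollary 1.6.19]{BH}.
\end{proof}

Recall that an ideal $J$ is called perfect if $\pdim_RR/J=\grade J$
holds.

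\begin{corollary}\label{cor:ci}
  Let $R$ be a ring, not necessarily local, and $J$ a perfect ideal of
  grade $c>0$. If $\p$ is minimal among the prime ideals in $\V(J)$ at
  which $J$ is not generated by a regular sequence, then one has
  \begin{equation*}
    \height\p\leq 2c(2^c+1)^2 \:.
  \end{equation*}
\end{corollary}

\begin{proof}
  For every $\q$ in $\V(J)$ the ideal $J_\q$ is perfect of grade $c$,
  so a regular sequence that generates it has length $c$. Apply
  Theorem \ref{thm:ci}, with $n=c$, to the ideal $J_\p$ in $R_\p$.
\end{proof}

\begin{remark}
  If $R$ is regular and $R/J$ is Cohen--Macaulay, then $J$ is perfect.
  Thus a Cohen--Macaulay isolated singularity of codimension $c$ in a
  regular local ring of dimension larger than $2c(2^c+1)^2$ is a
  complete intersection. The regular ring may have any characteristic
  and may be ramified.
\end{remark}

By a theorem of Horrocks \cite{Hor}, a vector bundle on the punctured
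spectrum $U$ of a regular local ring of dimension $d$ is trivial if
$\hh^i(U,-)$ vanishes on it for $0<i<d-1$. For a bundle of rank $r<d$,
the Syzygy Theorem \cite{EG} shows that vanishing for $0<i<r$ is
enough. In the next criterion, vanishing is required at neither end of
the range. On projective spaces, criteria of this kind are proved in
\cite{KPR}, for the range $1<i<d-2$, and by Malaspina and Rao
\cite{MR} for certain bundles of rank two.

\begin{theorem}\label{thm:bundle}
  Let $R$ be regular of dimension $d\geq2$ and $\cE$ a vector bundle
  of rank $r>0$ on $U=\Spec R\setminus\{\m\}$. Let $s$ and $t$ be
  nonnegative integers with $(s+t)N_p(r,0)<d$. If one has
  \begin{equation*}
    \hh^i(U,\cE)=0 \quad\text{for}\quad s<i<d-1-t \:,
  \end{equation*}
  then $\cE$ is trivial.
\end{theorem}

\begin{proof}
  As $N_p(r,0)$ is at least $2$, one has $2s<d$ and hence $s\leq d-2$.
  The modules $\hh^i(U,\cE)$ are $\m$-torsion for $i>0$ and, by local
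  duality, finitely generated for $i\leq d-2$. Truncation yields an
  exact triangle
  \begin{equation*}
    C\lra\rgam(U,\cE)\lra C'\lra \:,
  \end{equation*}
  where $C$ carries the cohomology in degrees $0,\ldots,s$ and $C'$
  carries the rest. The cohomology of $C'$ is $\m$-torsion, so one has
  $C|_U\simeq\cE$ and $\rgam_\m C'\simeq C'$. Since $\rgam_\m$
  vanishes on $\rgam(U,\cE)$, there are isomorphisms
  $\hh^i_\m(C)\cong\hh^{i-1}(C')$, and by hypothesis these modules are
  zero for $i<d-t$. That is, $\depth_RC\geq d-t$ holds.

  The complex $C$ has bounded and finitely generated homology, so it
  has a minimal finite free resolution $F$. One has $F_i=0$ for
  $i<-s$, and the Auslander--Buchsbaum Formula for complexes,
  $\pdim_RC=d-\depth_RC$, see \cite[Theorem 2.4]{FI}, yields $F_i=0$
  for $i>t$. The $s$-fold shift of $F$ is concentrated in degrees
  $0,\ldots,s+t$, and on $U$ it has size at most $(r\,|\,0)$ or
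  $(0\,|\,r)$, depending on the parity of $s$. Theorem \ref{thm:main},
  applied to the identity on this complex, shows that
  $\sum_i\rank_RF_i=\beta(F,\m)$ is at most $r$. On the other hand,
  $\cE$ is a subquotient of $F_0|_U$, so $F_0$ has rank at least $r$.
  Thus $F$ is a free module concentrated in degree $0$, and $\cE$ is
  trivial.
\end{proof}

\begin{remark}
  Koszul complexes show that the bound in Corollary \ref{cor:jump}
  must grow at least linearly in $n$, and generic matrices show that
  it must grow at least quadratically in $\rho$. We do not know if the
  two contributions have to be multiplied. For the identity morphism
  and $I=\m$ in Theorem \ref{thm:main}, one may ask if
  \begin{equation*}
    \dim R\leq n+ab+a+b
  \end{equation*}
  holds. This is true for $a=0=b$ and for $n=1$, by (1) and (2) in the
  introduction. By the Syzygy Theorem it is also true if $R$ is
  regular and $F$ resolves a module that is free of rank $a$ on the
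  punctured spectrum.
\end{remark}

\end{document}
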